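\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\markov}{\leftrightarrow}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}_2}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{im}
\allowdisplaybreaks

\begin{document}

\title{Cognitive Interference Channels with Confidential Messages: The Exact Strong Converse Exponent, and No Single-Letter Region for Two Stochastic Encoders}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Watanabe and Oohama found the capacity region of the cognitive interference channel with confidential messages when the cognitive transmitter has limited randomness and the other transmitter is deterministic. We strengthen their weak converse to an exponential strong converse and give the exact exponent in single-letter form. We then show that the assumption on the other transmitter cannot be removed. If both encoders may be stochastic, the capacity region has no single-letter characterization, and achievability of a given rate triple is undecidable.
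\end{abstract}

\section{Introduction}

In the cognitive interference channel with confidential messages (CICC) of Liang \emph{et al.}~\cite{liang}, a primary transmitter, Charlie, sends a common message to two receivers, Bob and Eve. A cognitive transmitter, Alice, knows that message and sends further messages to Bob, one of which has to be hidden from Eve. Watanabe and Oohama \cite{wo} charged Alice for the dummy randomness of her encoder and found the exact trade-off between its rate and the message rates.

Their theorem leaves two questions. First, its converse is a weak converse, so it does not say how badly codes fail outside the region. Second, it assumes that Charlie is deterministic, although a transmitter with no secret of his own can help by jamming Eve \cite{tang}. This paper answers both.

For the first question, a strong converse for the general wiretap channel was proved by Tyagi and Watanabe \cite{tw}; see also \cite{gw}. Oohama \cite{oohama} gave a lower bound on the strong converse exponent of the broadcast channel with degraded message sets. Recently, Cheng, Hirche and Tomamichel \cite{cht} expressed the exact exponent of classical and quantum wiretap channels by a regularized, multi-letter quantity. We obtain a single-letter formula for the whole CICC with limited randomness and conditionally independent outputs. The proof combines the change of channel of Dueck and K\"orner \cite{dk}, the change of measure of \cite{tw}, and the auxiliary variables of \cite{wo}. The new point is that the optimal changed measure keeps the two outputs conditionally independent, so single-letterization loses nothing.

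For the second question, one would like a single-letter region, in the sense discussed by K\"orner \cite{korner}, that allows both encoders to randomize. We prove that none exists. Earlier negative results concern channels with memory \cite{elkouss,agarwal}, or networks and matroids of unbounded size \cite{li,ky}. We know of none for a memoryless channel with two senders and two receivers. Our proof uses the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{ggmt} to force Charlie's jamming signal onto a subgroup, and then forces the subgroup to encode a solution of prescribed matrix equations. The step from approximate matrix equations to the word problem follows K\"uhne and Yashfe \cite{ky}. The use of an infinite family of inequalities is in the spirit of Mat\'u\v{s} \cite{matus}.

A remark on the criterion is needed. Outside the capacity region a code can trade reliability against secrecy, so an exponent must measure them jointly. We use the fidelity criterion of \cite{cht}. The resulting strong converse also holds under separate constraints on errors and leakage.

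Section \ref{sec:main} gives the formulation and the results, and Section \ref{sec:proof} gives the proofs. The appendices contain the tool from additive combinatorics and some routine arguments.

\section{Problem Formulation and Main Results}\label{sec:main}

Alphabets are finite, rates are nonnegative, and logarithms are to base 2. Bob and Eve observe the outputs of memoryless channels $W_Y(y|x_1,x_2)$ and $W_Z(z|x_1,x_2)$. The common message $K$, the private message $L$, the confidential message $S$ and the dummy randomness $A$ are independent and uniform on $\mathcal K,\mathcal L,\mathcal S,\mathcal A$. Alice sends a function $X_1^n$ of $\Omega=(K,L,S,A)$, and Charlie sends a function $X_2^n$ of $K$. Bob decodes $(K,L,S)$ and Eve decodes $K$, with error probabilities $\varepsilon_Y$ and $\varepsilon_Z$. The rates of the code are
\[
\tfrac1n(\log|\mathcal A|,\log|\mathcal K|,\log|\mathcal L|,\log|\mathcal S|).
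\]

\begin{definition}\label{def:ach}
$R=(R_d,R_0,R_1,R_s)$ is \emph{achievable} if there are codes for which $\varepsilon_Y$, $\varepsilon_Z$ and $I(S;Z^n)$ tend to zero and whose four rates have, respectively, $\limsup\le R_d$, $\liminf\ge R_0$, $\lim=R_1$ and $\liminf\ge R_s$. The set of achievable quadruples is $\mathcal R$.
\end{definition}

Let $\mathcal P$ be the set of laws $P$ of finite random variables $Y\markov T\markov Z$, together with functions
\[
V=V(T),\qquad U=U(V),\qquad X_2=X_2(U),\qquad X_1=X_1(T).
\]
The channels $P_{Y|T}$ and $P_{Z|T}$ are arbitrary. Their distance from the true channels is $\Delta(P)=\EE\,c(T)$, where
\[
c(t)=D\big(P_{Y|T=t}\|W_Y(\cdot|X_1(t),X_2(t))\big)+D\big(P_{Z|T=t}\|W_Z(\cdot|X_1(t),X_2(t))\big).
\]
Let $\mathcal R(P)$ be the set of quadruples that satisfy
\begin{align}
R_0&\le\min[I(U;Y),I(U;Z)],\label{e1}\\
R_1+R_s&\le I(V;Y|X_2),\label{e2}\\
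R_0+R_1+R_s&\le I(V;Y|U)+\min[I(U;Y),I(U;Z)],\label{e3}\\
R_s&\le I(V;Y|U)-I(V;Z|U),\label{e4}\\
R_1+R_d&\ge I(T;Z|U),\label{e5}\\
R_d&\ge I(T;Z|V).\label{e6}
\end{align}
When $\Delta(P)=0$, one may replace $T$ by $X_1$ in \eqref{e5} and \eqref{e6}. After $X_2$ is absorbed into $U$, and $U$ into $V$, the main theorem of \cite{wo} reads as follows.

\begin{theorem}[\cite{wo}]\label{thm:wo}
$\mathcal R$ is the union of $\mathcal R(P)$ over $P\in\mathcal P$ with $\Delta(P)=0$.
\end{theorem}

The model specifies only the two marginal channels. As in \cite{oohama}, we take their outputs to be independent given the inputs. Let $\mathcal C$ be the event that both decoders are correct. The \emph{fidelity} of a code is
\[
F=\max_Q\Big(\sum_{s,z^n}\sqrt{\Pr[S=s,Z^n=z^n,\mathcal C]\,Q(z^n)/|\mathcal S|}\Big)^2,
\]
where $Q$ ranges over laws on $\mathcal Z^n$. It equals one exactly when the code is error-free and perfectly secret. Define
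\begin{equation}\label{eq:E}
E(R)=\min\big\{\Delta(P)+(R_0-r_0)+(R_1+R_s-r_1-r_s)+(R_s-r_s)\big\},
\end{equation}
where the minimum is over $P\in\mathcal P$ and $(R_d,r_0,r_1,r_s)\in\mathcal R(P)$ such that the three bracketed terms are nonnegative.

Our first result is the following.

\begin{theorem}\label{thm:exp}
Every code of length $n$ and rates $R$ satisfies $F\le2^{-nE(R)}$. For every $R$, there are codes whose rates converge to $R$ and for which $-\frac1n\log F\to E(R)$. The function $E$ is lower semicontinuous and vanishes exactly on $\mathcal R$. In \eqref{eq:E} it suffices to take $|\mathcal T|\le|\mathcal X_2|(|\mathcal Y|+|\mathcal Z|+5)^3$.
\end{theorem}
\begin{IEEEproof}
See Sections \ref{sec:direct} and \ref{sec:converse} and Appendix \ref{app:card}.
\end{IEEEproof}

\begin{remark}
If $|\mathcal S|=1$, then $F=\Pr[\mathcal C]$. Taking also $|\mathcal X_2|=1$ gives the exact exponent of the problem in \cite{oohama}. Taking $|\mathcal X_2|=1$ and $R_0=R_1=0$ gives a single-letter exponent for the wiretap channel with conditionally independent outputs.
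\end{remark}

Let $\delta$ be the total variation distance between $P_{SZ^n}$ and $P_S\times P_{Z^n}$. The next statement involves only the marginal channels, so it holds for any joint law of the outputs.

\begin{corollary}\label{cor:sc}
Suppose a code has $\varepsilon_Y+\varepsilon_Z+\delta<1$, and put $\lambda=-\frac2n\log(1-\varepsilon_Y-\varepsilon_Z-\delta)$. Then for some $P$ with $\Delta(P)=0$, its rates satisfy each of \eqref{e1}--\eqref{e6} up to an additive term
\[
\lambda+12\sqrt{\lambda\max(|\mathcal Y|,|\mathcal Z|)}.
\]
In particular, $\mathcal R$ does not grow if we only require $\limsup(\varepsilon_Y+\varepsilon_Z+\delta)<1$.
\end{corollary}
\begin{IEEEproof}
See Appendix \ref{app:cor}.
\end{IEEEproof}

The order $n^{-1/2}$ is optimal already for a single-user channel. The threshold 1 is optimal already for the wiretap channel \cite{gw}.

We now drop the assumption on Charlie. Let $\mathcal R_{\rm sto}$ be the set of triples $(R_0,R_1,R_s)$ that are achievable, as in Definition \ref{def:ach}, when Alice and Charlie have independent and unlimited private randomness. Our second result is the following.

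\begin{theorem}\label{thm:nogo}
(a) There are fixed alphabets, channels $W^t=(W_Y^t,W_Z^t)$ and triples $R^t$, whose entries are rational functions of a real parameter $t\ge1$, such that
\[
R^t\in\mathcal R_{\rm sto}(W^t)\quad\text{if and only if}\quad t\text{ is an integer}.
\]
(b) No algorithm decides, given rational channels $W$ and a rational triple $R$, whether $R\in\mathcal R_{\rm sto}(W)$.

Both statements remain true if Alice's randomness is limited to any rate $R_d\ge0$, or Charlie's to any rate at least $R_s$, or both.
\end{theorem}
\begin{IEEEproof}
See Sections \ref{sec:nogo}--\ref{sec:redconv}.
\end{IEEEproof}

Fix the alphabets. By a \emph{single-letter characterization} we mean a finite formula for the relation ``$R$ is achievable over $W$'', built from the entries of $R$ and $W$, real constants, $+,\times,\exp,<,=$, logical connectives, and quantifiers over real numbers. This covers every expression in information quantities of finitely many auxiliary variables with bounded ranges. It allows unions, intersections, closures, convex hulls, and extensions to any fixed number of letters. Theorem \ref{thm:wo} is of this kind. Some bound on the ranges has to be required, in view of \cite{li2}.

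\begin{corollary}\label{cor:nogo}
For the alphabets of Theorem \ref{thm:nogo}(a), $\mathcal R_{\rm sto}$ has no single-letter characterization. The same holds for the region in which the randomness rates of both senders are additional coordinates.
\end{corollary}
\begin{IEEEproof}
By Wilkie's theorem \cite{wilkie}, a subset of $\mathbb R$ defined by such a formula is a finite union of points and intervals. Substituting $W^t$ and $R^t$ would define the positive integers.
\end{IEEEproof}

\begin{remark}
Our alphabets are very large, and all three messages are used. We do not settle the case $R_0=R_1=0$, or whether $\mathcal R_{\rm sto}$ can be approximated by an algorithm. Nor do we determine the exact exponent when the outputs are correlated given the inputs.
\end{remark}

\section{Proof of Main Results}\label{sec:proof}

\subsection{Proof of Direct Part of Theorem \ref{thm:exp}}\label{sec:direct}

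Let $\Pi$ be the law of $(\Omega,Y^n,Z^n)$ under a given code. For another law $\tilde\Pi$, put
\[
J(\tilde\Pi)=D(\tilde\Pi\|\Pi)+\log|\mathcal S|-H_{\tilde\Pi}(S|Z^n).
\]
Both parts of the theorem rest on the following formula.

\begin{lemma}\label{lem:var}
If $F>0$, then $-\log F=\min\{J(\tilde\Pi):\tilde\Pi(\mathcal C)=1\}$, and some minimizer satisfies $Y^n\markov\Omega\markov Z^n$.
\end{lemma}
\begin{IEEEproof}
See Appendix \ref{app:var}.
\end{IEEEproof}

Let $(P,r)$ attain \eqref{eq:E}. Fix $\eta>0$ and put $r_i'=\max(r_i-\eta,0)$ for $i=0,1,s$.

\emph{A test channel.} Let $\mathcal T_N$ be the set of sequences $t^N$ with $\sum_ic(t_i)\le N(\Delta(P)+\eta)$. Its probability under $P_T^N$ tends to one. Consider the CICC in which Alice's alphabet is $\mathcal T_N$ and Charlie's is $X_2(\mathcal T_N)$. On inputs $(t^N,x^N)$ with $X_2(t^N)=x^N$, the outputs are drawn from $P_{Y|T}^N$ and $P_{Z|T}^N$. On other inputs, $t^N$ is first replaced by a fixed element of $\mathcal T_N$ consistent with $x^N$. Alice knows Charlie's codeword and can make this replacement herself, so we may assume that her inputs are always consistent.

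Draw $T^N$ from $P_T^N$ conditioned on $\mathcal T_N$, and use $U^N,V^N$ as auxiliaries. Each mutual information in \eqref{e1}--\eqref{e6} is then $N$ times its single-letter value, up to $o(N)$. So for large $N$ the quadruple $N(R_d+2\eta,r_0',r_1',r_s')$ satisfies all six inequalities, unless $r_s'=0$ and the right side of \eqref{e4} is negative. In that case we replace $U^N$ by $V^N$. This makes that side zero and tightens no other inequality.

By Theorem \ref{thm:wo}, the test channel has codes, with messages $K',L',S'$, that achieve this quadruple. Let $n$ count original symbols. We may assume that the message rates converge to $r_0',r_1',r_s'$, with vanishing errors and $I(S';Z^n|K')=o(n)$. Indeed, this last quantity is $o(n)$ by Fano's inequality, and it is the average over $(k,s)$ of $D(P_{Z^n|k,s}\|P_{Z^n|k})$. Restricting $K'$ and $S'$ to random subsets therefore does not increase it, or the error probabilities, in expectation.

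\emph{The code.} The sign conditions in \eqref{eq:E} allow us to choose message sets with rates tending to $R_0,R_1,R_s$ such that
\[
\mathcal K\supset\mathcal K',\qquad\mathcal S=\mathcal S'\times\mathcal S'',\qquad\mathcal L\times\mathcal S''\supset\mathcal L'.
\]
On the embedded messages, Alice sends the image under $X_1(\cdot)$ of her test codeword, and Charlie sends his test codeword. Other messages are encoded arbitrarily. The decoders are those of the test code. Lengths not divisible by $N$ are handled by padding.

Let $\tilde\Pi$ be the law of the test system, transported by the embedding. Then $p=\tilde\Pi(\mathcal C)\to1$, and
\begin{align*}
D(\tilde\Pi\|\Pi)&\le n\big[R_0+R_1+R_s-r_0'-r_1'-r_s'+\Delta(P)+\eta\big]+o(n),\\
H_{\tilde\Pi}(S|Z^n)&\ge H_{\tilde\Pi}(S'|Z^n)\ge nr_s'-o(n).
\end{align*}
After conditioning $\tilde\Pi$ on $\mathcal C$, the divergence is at most $(D(\tilde\Pi\|\Pi)+1)/p$, and the entropy has dropped by at most $1+(1-p)\log|\mathcal S|$. Lemma \ref{lem:var} gives
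\[
-\log F\le n(E(R)+5\eta)+o(n).
\]
Let $\eta\to0$ along a diagonal sequence, adding unused dummy randomness if necessary. The converse part and lower semicontinuity show that $-\frac1n\log F\to E(R)$. \hfill\IEEEQED

\subsection{Proof of Converse Part of Theorem \ref{thm:exp}}\label{sec:converse}

Assume $F>0$. All quantities below refer to the minimizer in Lemma \ref{lem:var}, under which both decoders are always correct. Put
\[
U_t=(K,Y^{t-1},Z_{t+1}^n),\qquad V_t=(U_t,L,S),\qquad T_t=(V_t,A).
\]
Evaluate all variables at an independent uniform time, and include that time in $U,V,T$.

Since $Y^n\markov\Omega\markov Z^n$, we have $Y_t\markov T_t\markov Z_t$, so this defines some $P\in\mathcal P$. For the same reason,
\begin{equation}\label{eq:key}
\tilde\Pi_{Y_t|T_t}=\tilde\Pi_{Y_t|\Omega Y^{t-1}},\qquad
\tilde\Pi_{Z_t|T_t}=\tilde\Pi_{Z_t|\Omega Z_{t+1}^n}.
\end{equation}
Apply the chain rule forward in time for $Y^n$ and backward for $Z^n$. By \eqref{eq:key},
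\begin{equation}\label{eq:D}
D(\tilde\Pi\|\Pi)=\log(|\mathcal A||\mathcal K||\mathcal L||\mathcal S|)-H(\Omega)+n\Delta(P)
\ge n[R_0+R_1+R_s+\Delta(P)]-H(K,L,S).
\end{equation}

Define $nr_0=H(K)$, $nm=H(L,S|K)$ and $ne=H(L,S|K,Z^n)$. The chain rule and Csisz\'ar's sum identity hold for arbitrary joint laws, and they give
\begin{align*}
nr_0&=I(K;Y^n)\le nI(U;Y),\qquad nr_0=I(K;Z^n)\le nI(U;Z),\\
nm&=I(L,S;Y^n|K)\le\textstyle\sum_t[H(Y_t|X_{2t})-H(Y_t|V_t)]\le nI(V;Y|X_2),\\
ne&=I(L,S;Y^n|K)-I(L,S;Z^n|K)=n[I(V;Y|U)-I(V;Z|U)],\\
n(r_0+m)&=I(K,L,S;Y^n)\le nI(V;Y)=n[I(V;Y|U)+I(U;Y)],\\
n(r_0+m)&=I(K,L,S;Z^n)+ne\le nI(V;Z)+ne=n[I(V;Y|U)+I(U;Z)].
\end{align*}
By \eqref{eq:key}, $H(Z^n|\Omega)=\sum_tH(Z_t|T_t)$. Therefore
\begin{align*}
nR_d&\ge I(A;Z^n|K,L,S)\ge\textstyle\sum_t[H(Z_t|V_t)-H(Z_t|T_t)]=nI(T;Z|V),\\
n(m-e+R_d)&\ge I(L,S,A;Z^n|K)\ge\textstyle\sum_t[H(Z_t|U_t)-H(Z_t|T_t)]=nI(T;Z|U).
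\end{align*}

Set $r_s=\min(e,R_s)$ and $r_1=m-r_s\ge0$. The inequalities above say that $(R_d,r_0,r_1,r_s)\in\mathcal R(P)$, and the brackets in \eqref{eq:E} are nonnegative. Moreover, $H(S|Z^n)=H(S|K,Z^n)\le nr_s$. With \eqref{eq:D}, this gives $-\log F=J(\tilde\Pi)\ge nE(R)$. \hfill\IEEEQED

\subsection{Proof of Theorem \ref{thm:nogo}}\label{sec:nogo}

Let $\mathcal E$ be a finite set of integer polynomials in noncommuting variables $\xi_1,\dots,\xi_m$, where $m\ge2$. For $\mathbb K\in\{\QQ,\FF\}$, call $\gamma\in[0,1]^2$ \emph{$\mathbb K$-feasible} if for every $\epsilon>0$ there are $N\ge1$ and integer $N\times N$ matrices $\xi_1,\dots,\xi_m$ with
\[
\rank_{\mathbb K}f(\xi)\le\epsilon N\quad(f\in\mathcal E),\qquad
\rank_{\FF}\xi_i\ge(\gamma_i-\epsilon)N\quad(i=1,2).
\]
The theorem follows from the next lemma.

\begin{lemma}\label{lem:red}
From $\mathcal E$ one can compute alphabets, channels $W^\gamma$ and triples $R^\gamma$, whose entries are polynomials in $\gamma$ with rational coefficients, such that the following hold.
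\begin{enumerate}
\item If $\gamma$ is $\QQ$-feasible, then $R^\gamma$ is achievable over $W^\gamma$. Alice needs no randomness, and Charlie needs rate at most $R_s$.
\item If $R^\gamma\in\mathcal R_{\rm sto}(W^\gamma)$, then $\gamma$ is $\FF$-feasible.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
See Sections \ref{sec:construction}--\ref{sec:redconv}.
\end{IEEEproof}

\emph{Proof of (a).} Use the variables $\xi_1,\xi_2,x,z,a,b$, write $y=xz$, and take
\[
\mathcal E=\{xy-yx,\ \ \xi_1-ax-by,\ \ x\xi_2\},\qquad
\gamma=\Big(1-\frac2{t(t+1)},\ \frac2{t+1}\Big).
\]

Let $t$ be an integer. Take a basis $e_{i,j}$, $1\le i\le j\le t$, so that $N=t(t+1)/2$. Read $e_{i,j}$ as $0$ outside this range. Put
\[
xe_{i,j}=e_{i-1,j},\qquad ze_{i,j}=e_{i+1,j+1},\qquad ae_{i,j}=e_{i+1,j},\qquad be_{1,j}=e_{1,j-1},
\]
and $be_{i,j}=0$ for $i>1$. Then $ye_{i,j}=e_{i,j+1}$, so $xy=yx$. The matrix $\xi_1=ax+by$ is the coordinate projection that kills only $e_{1,t}$, so its rank is $N-1=\gamma_1N$. Let $\xi_2$ be the coordinate projection onto the span of the $e_{1,j}$. Then $x\xi_2=0$, and $\xi_2$ has rank $t=\gamma_2N$. Thus $\gamma$ is $\QQ$-feasible.

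Conversely, let $\gamma$ be $\FF$-feasible, and work over $\FF$. Put $\mathcal N_j=\ker x\cap\im x^{j-1}$. The second and third polynomials give
\[
\dim(\ker x\cap\ker y)\le(1-\gamma_1+2\epsilon)N,\qquad\dim\mathcal N_1\ge(\gamma_2-2\epsilon)N.
\]
The map $x^{j-1}$ takes $\ker x^j$ onto $\mathcal N_j$, with kernel $\ker x^{j-1}$. Since $\rank(xy-yx)\le\epsilon N$, all $v$ in a subspace of $\ker x^j$ of codimension at most $j\epsilon N$ satisfy
\[
yx^{j-1}v=x^{j-1}yv=x^jzv,\qquad xyx^{j-1}v=yx^jv=0.
\]
So $y$ maps a subspace of $\mathcal N_j$ of codimension at most $j\epsilon N$ into $\mathcal N_{j+1}$, with kernel inside $\ker x\cap\ker y$. Hence
\[
\dim\mathcal N_{j+1}\ge\dim\mathcal N_j-(1-\gamma_1+(j+2)\epsilon)N.
\]
For each integer $s\ge1$ we have $\sum_{j\le s}\dim\mathcal N_j=\dim\ker x^s\le N$. Letting $\epsilon\to0$ yields
\[
s\gamma_2-\binom s2(1-\gamma_1)\le1,\qquad\text{that is,}\qquad(t-s)(t-s+1)\ge0.
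\]
If $t$ is not an integer, this fails for $s=\lceil t\rceil$. Lemma \ref{lem:red} now gives (a).

\emph{Proof of (b).} There is a finitely presented solvable group with undecidable word problem \cite{khar}. Introduce variables $a_i,a_i'$ for its generators and their inverses. Given a word $\omega$, let $\mathcal E$ consist of $a_ia_i'-1$ and $a_i'a_i-1$ for each $i$, of $\rho-1$ for each relator $\rho$, and of $\xi_1-(\omega-1)$. Take $\gamma=(1/2,0)$.

If $\omega$ is trivial in the group, then $\xi_1$ lies in the two-sided ideal generated by $\mathcal E$. Its rank is then $O(\epsilon)N$, so $\gamma$ is not $\FF$-feasible.

Suppose $\omega$ is nontrivial. Solvable groups are amenable, so we can extend left multiplication by each generator to a permutation of a F\o lner set of size $N$. Choose the set so that each relator fixes, and $\omega$ moves, all but $\epsilon N$ points. Use these permutation matrices and their inverses, and put $\xi_1=\omega-1$. Each $\rho-1$ has at most $\epsilon N$ nonzero columns. The rank of $\xi_1$ over $\FF$ is $N$ minus the number of cycles of $\omega$, hence at least $(1-\epsilon)N/2$. So $\gamma$ is $\QQ$-feasible.

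Thus $R^\gamma$ is achievable exactly when $\omega$ is nontrivial. The last assertion of the theorem follows from the bounds on randomness in Lemma \ref{lem:red}. \hfill\IEEEQED

\subsection{Construction for Lemma \ref{lem:red}}\label{sec:construction}

The idea is as follows. The rates will force Charlie's jamming signal to be nearly uniform on a coset of a subgroup. The interference that this subgroup causes at Bob has $k$ nested binary layers, and the private rate will force them to be nearly equal. Each layer imposes one condition on the resulting common subspace.

By introducing a new variable for each product, we may assume that every polynomial in $\mathcal E$ has the form $p_1p_2-p_3$ with $p_1,p_2,p_3$ affine. This changes the ranks of the errors by at most a constant factor, so feasibility is unaffected. Put $\xi_0=1$ and regard each $p_i$ as a linear form in $m+1$ variables.

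Let $d=2(m+1)$ and $k=4+|\mathcal E|$. Write the points of $\ZZ^d$ as $(r,r')$, with coordinates $r_0,\dots,r_m$ and $r_0',\dots,r_m'$. Define lattices $\Gamma_0,\dots,\Gamma_{k-1}\subset\ZZ^d$ by
\[
\Gamma_0=\ZZ^d,\qquad\Gamma_1=\{r'=0\},\qquad\Gamma_2=\{r=0\},\qquad\Gamma_3=\{r=r'\},
\]
and, with one index $j\ge4$ for each polynomial,
\[
\Gamma_j=\{r_0'=p_2(r),\ p_1(r')=p_3(r)\}.
\]
Let $\varphi_0=(r_0,r_0')$ and $\varphi_2=r_0'$, and let $\varphi_j=r_0$ for all other $j$. Put $\ell_j=2(k-j)$ and
\[
M_j=\Gamma_j/2^{\ell_j}\Gamma_j,\qquad G_0=(\ZZ/2^{\ell_0})^2,\qquad G_j=\ZZ/2^{\ell_j}\ \ (j\ge1).
\]
Let $M=\bigoplus_jM_j$, $G=\bigoplus_jG_j$, $B=(\ZZ/2^k)^d$ and $g=\log|G|$. We use the homomorphisms
\[
\varphi=\bigoplus_j\varphi_j:M\to G,\qquad\beta:M\to B,\quad\beta(x)=\sum_j2^jx_j\bmod2^k,
\]
and the maps $\psi_1,\psi_2:B\to\FF$ that read $r_1$ and $r_2'$ modulo 2. On sequences, all maps act letter by letter.

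Alice's input is $(u,w,c)$ and Charlie's is $(x,c')$, where $u,x\in M$, $w\in B$ and $c,c'\in M\times B$. The outputs are
\[
Z=(u+x,\ w),\qquad Y=(\Phi,\ w+\beta x,\ c',\ e_1,\ e_2).
\]
Here $\Phi=\varphi u$ if $c=c'$, and otherwise $\Phi$ is uniform noise on $G$. Independently, $e_i$ equals $\psi_i\beta x$ with probability $\gamma_i$ and is an erasure otherwise. We write $\Theta$ for the erasure pattern. The rates are
\[
R_s=g,\qquad R_1=\log|B|-2k+\gamma_1+\gamma_2,\qquad R_0=\log(|M||B|)-R_1-R_s.
\]
They are nonnegative because $|M|\ge|G|$ and $\log|B|=kd$.

\subsection{Proof of Direct Part of Lemma \ref{lem:red}}

Take matrices that witness $\QQ$-feasibility for a given $\epsilon$. By taking direct sums, we may assume that $N$ is large. Write $\xi a=(\xi_0a,\dots,\xi_ma)$, and put
\[
\mathcal G=\{(\xi a,\xi a'):a,a'\in\ZZ^N\}\subset(\ZZ^d)^N.
\]
Let $\Lambda_j$ be the image of $\mathcal G\cap\Gamma_j^N$ in $M_j^N$, and let $\Lambda=\bigoplus_j\Lambda_j$.

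The map $\varphi_j$ takes $\mathcal G\cap\Gamma_j^N$ isomorphically onto $\ZZ^{2N}$ for $j=0$, onto $\ZZ^N$ for $j=1,2,3$, and onto the kernel of $(p_1p_2-p_3)(\xi)$ for $j\ge4$. This kernel is a direct summand of $\ZZ^N$ of rank at least $(1-\epsilon)N$. In each case, if the rank is $\rho_j$, then $|\Lambda_j|\le2^{\ell_j\rho_j}=|\varphi_j\Lambda_j|$. Thus $\varphi$ is injective on $\Lambda$, and
\[
(1-\epsilon)Ng\le\log|\Lambda|\le Ng.
\]
Also, $\beta\Lambda$ is the reduction of $\mathcal G$ modulo $2^k$.

Let $x$ be uniform on $\Lambda$. Then $H(\beta x)=2kN$. Further, $\psi_1\beta x=\xi_1a$ and $\psi_2\beta x=\xi_2a'$, with $a,a'$ independent and uniform on $\FF^N$. So $H(e_1,e_2|\Theta)$ is the sum over $i=1,2$ of the expected dimension of the projection of the column space of $\xi_i\bmod2$ onto the unerased positions.

We may conjugate all the matrices by an element of $GL_N(\ZZ)$, and this group maps onto $GL_N(\FF)$. So we may make each of the two column spaces uniformly distributed among subspaces of its dimension $\rho$. For $s$ fixed positions, the kernel of the projection has expected size at most $1+2^{\rho-s}$. By Jensen's inequality, the image has expected dimension at least $\min(\rho,s)-1$. The number of unerased positions is binomial with mean $\gamma_iN$. Hence, for large $N$, some conjugate satisfies
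\[
H(e_1,e_2|\Theta)\ge(\gamma_1+\gamma_2-3\epsilon)N.
\]
For $w$ uniform on $B^N$ and independent of $x$, it follows that
\begin{equation}\label{eq:wlink}
I(w;w+\beta x,e_1,e_2)=N\log|B|+H(e_1,e_2|\Theta)-H(\beta x)\ge N(R_1-3\epsilon).
\end{equation}

Now code over many blocks of length $N$. Split $K=(K_1,K_2)$, with rates $\log|M|-g$ and $\log|B|-R_1$. The senders proceed as follows.
\begin{itemize}
\item Both send the same injective encoding $c=c'$ of $K$.
\item Charlie draws $x$ uniformly from $\Lambda$, independently in each block.
\item In each block, Alice sends as $u$ a coset representative of $\Lambda$ determined by $K_1$, plus an element of $\Lambda$ determined by $S$. The rate of $S$ is $\frac1N\log|\Lambda|$.
\item Alice takes $w$ from a uniformly random codebook indexed by $(K_2,L)$, where $L$ has rate $R_1-4\epsilon$.
\end{itemize}
Eve reads $K_1$ from the cosets of $u+x$. She reads $K_2$ from $w$ with vanishing error, since the codebook has rate below $\log|B|$. Bob reads $K$ from $c'$ and then $S$ from $\varphi u$. He decodes $L$ by \eqref{eq:wlink} and Shannon's random coding theorem. Some codebook makes both errors vanish.

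Since $u+x$ is uniform on its coset whatever $S$ is, $I(S;Z^n)=0$. Charlie uses at most $g$ random bits per symbol. Letting $\epsilon\to0$ along a diagonal sequence proves the claim. \hfill\IEEEQED

\subsection{Proof of Converse Part of Lemma \ref{lem:red}}\label{sec:redconv}

Take codes that achieve $R^\gamma$. The letters $u,w,x,\dots$ now denote sequences of length $n$, and $\lesssim$ denotes inequality up to $o(n)$. Given $K$, Charlie's input is independent of $(L,S,X_1^n)$. Since Eve decodes $K$, we have $I(S;Z^n|K)\le I(S;Z^n)+H(K|Z^n)=o(n)$. Hence
\begin{equation}\label{eq:sec}
ng\lesssim H(S|K,Z^n)\le H(S|K,w).
\end{equation}

\emph{Step 1: $c'$ carries only $K$.} Let $\mu$ be the expected fraction of positions at which $c\ne c'$. Bob's output is a function of $(\Phi,w,X_2^n,\Theta)$, and $(X_2^n,\Theta)$ is independent of $(S,w)$ given $K$. By \eqref{eq:sec} and Fano's inequality,
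\[
ng\lesssim I(S;\Phi|K,w,X_2^n,\Theta)\le H(\Phi)-H(\Phi|K,S,X_1^n,X_2^n,\Theta)\le ng-n\mu g.
\]
So $\mu\to0$. Fano's inequality for each letter gives $H(\Phi|\varphi u)=o(n)$ and $H(c'|K)=H(c'|K,c)=o(n)$.

Put $Y^\circ=(\varphi u,w+\beta x,e_1,e_2)$. It follows that $H(L,S|K,Y^\circ)=o(n)$, and so $n(R_1+R_s)\lesssim I(u,w;Y^\circ|K)$. We bound this mutual information in two ways:
\begin{align}
n(R_1+R_s)&\lesssim H(\varphi u,w|K),\label{eq:b1}\\
n(R_1+R_s)&\lesssim ng+n\log|B|+\textstyle\sum_iH(e_i|K,\Theta)-H(\beta x|K).\label{eq:b2}
\end{align}
The first holds because $Y^\circ$ depends on $u$ only through $\varphi u$. The second uses $H(Y^\circ|K,u,w,\Theta)=H(\beta x|K)$.

\emph{Step 2: the jamming signal is close to a subgroup.} Eve decodes $K$, so
\[
H(Z^n|K)\lesssim n\log(|M||B|)-nR_0=n(R_1+R_s).
\]
Combining this with \eqref{eq:b1} gives
\[
n(R_1+R_s)\lesssim H(\varphi u,w|K)\le H(u,w|K)\le H(u+x,w|K)\lesssim n(R_1+R_s).
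\]
Thus the entropies of $\varphi u$, $u$ and $u+x$ given $(K,w)$ agree up to $o(n)$, and the first is at most $ng$. Next, $(Z^n,x,\Theta)$ determines $Y^\circ$, so $H(S|K,Z^n,x)=o(n)$. By \eqref{eq:sec},
\[
ng\lesssim H(x|K,Z^n)\le H(x|K,w)\le H(u+x|K,w).
\]
Therefore each of $\varphi u$, $u$, $x$ and $u+x$ has entropy $ng+o(n)$ given $(K,w)$.

For each value of $(K,w)$, the variables $u$ and $x$ are independent, and $2^{2k}M^n=0$. Lemma \ref{lem:pfr} in Appendix \ref{app:pfr} gives a subgroup $\Lambda\subset M^n$ depending on $(K,w)$. For each homomorphism $\pi$ used here, the entropies of $\pi u$ and $\pi x$, given the value of $(K,w)$, differ from $\log|\pi\Lambda|$ by $o(n)$ in mean absolute value. In particular,
\[
\sigma:=\log|\Lambda\cap\ker\varphi|+\log[G^n:\varphi\Lambda]=\log|\Lambda|+ng-2\log|\varphi\Lambda|
\]
is nonnegative and has mean $o(n)$.

For each value of $K$, the entropy of $e_i$ given $\Theta$ is at most $n\gamma_i$, and it is at most the entropy of $\psi_i\beta x$. Since $x$ is independent of $w$ given $K$, \eqref{eq:b2} becomes
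\begin{equation}\label{eq:b3}
\EE\Big[\log|\beta\Lambda|-2kn+\sum_{i=1,2}\big(n\gamma_i-\log|\psi_i\beta\Lambda|\big)^+\Big]\le o(n).
\end{equation}

\emph{Step 3: the layers nearly coincide.} For $0\le j<k$, define
\[
V_j=\{v\bmod2:v\in B^n,\ 2^jv\in\beta\Lambda\}\subset(\FF^d)^n.
\]
These subspaces increase with $j$. The space $V_j$ is isomorphic to $(\beta\Lambda\cap2^jB^n)/(\beta\Lambda\cap2^{j+1}B^n)$, so $\log|\beta\Lambda|=\sum_j\dim V_j$. Also $\psi_i\beta\Lambda=\psi_iV_0$. Let $\bar\Gamma_j$ be the image of $\Gamma_j$ in $\FF^d$. We claim that
\begin{equation}\label{eq:test}
\varphi_j(V_j\cap\bar\Gamma_j^n)\text{ has codimension at most }\sigma\text{ in }G_j^n/2G_j^n.
\end{equation}

To see this, let $\Lambda'=\Lambda\cap\varphi^{-1}(G_j^n)$ and $\Lambda''=\{h\in\Lambda':2^{\ell_j}h=0\}$. The index of $\varphi\Lambda'$ in $G_j^n$ is at most $[G^n:\varphi\Lambda]$. Multiplication by $2^{\ell_j}$ maps $\Lambda'$ into $\Lambda\cap\ker\varphi$, so $[\Lambda':\Lambda'']\le|\Lambda\cap\ker\varphi|$. Hence $\varphi\Lambda''$ has index at most $2^\sigma$ in $G_j^n$.

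Let $h\in\Lambda''$ and $i<j$. Since $M_i^n$ is free over $\ZZ/2^{\ell_i}$, the component $h_i$ is divisible by $2^{\ell_i-\ell_j}=4^{j-i}$. So $2^ih_i$ is divisible by $2^{j+1}$. For $i>j$ this is trivially true. Thus $\beta h\equiv2^jh_j\pmod{2^{j+1}}$, and $h_j\bmod2$ lies in $V_j\cap\bar\Gamma_j^n$. This proves \eqref{eq:test}.

The case $j=0$ gives $\dim V_j\ge\dim V_0\ge2n-\sigma$ for all $j$. By \eqref{eq:b3}, the nonnegative variables $\sigma$, $\dim V_j-2n+\sigma$ and $(n\gamma_i-\dim\psi_iV_0)^+$ all have mean $o(n)$. Fix a value of $(K,w)$ at which they are all $o(n)$, and write $V_*=V_{k-1}$. Then
\[
\dim V_*\le2n+o(n),\qquad\dim\psi_iV_*\ge n\gamma_i-o(n),
\]
and $\varphi_j(V_*\cap\bar\Gamma_j^n)$ has codimension $o(n)$ for every $j$.

\emph{Step 4: the matrices.} Use this last property for $j=1,2$, choosing linear sections of $\varphi_1$ and $\varphi_2$. We obtain $n\times n$ matrices $\xi_l,\xi_l'$ over $\FF$, with $\xi_0=\xi_0'=I$, such that $(\xi a,0)$ and $(0,\xi'a')$ lie in $V_*$ for all $a,a'$ in subspaces of codimension $o(n)$. Hence
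\[
\mathcal G=\{(\xi a,\xi'a'):a,a'\in\FF^n\}
\]
meets $V_*$ in dimension at least $2n-o(n)$. So $\mathcal G\cap V_*$ has codimension $o(n)$ in $V_*$. It follows that $\varphi_j(\mathcal G\cap\bar\Gamma_j^n)$ has codimension $o(n)$ for every $j$.

For $j=3$, this says that $\rank(\xi_l-\xi_l')=o(n)$ for all $l$. For $j\ge4$, it says that $p_1(\xi')p_2(\xi)a=p_3(\xi)a$ on a subspace of codimension $o(n)$. Thus every polynomial of $\mathcal E$ has rank $o(n)$ at $\xi$. Finally,
\[
n\gamma_1\lesssim\dim\psi_1\mathcal G=\rank\xi_1,\qquad
n\gamma_2\lesssim\dim\psi_2\mathcal G=\rank\xi_2'\lesssim\rank\xi_2.
\]
Lifting the matrices to $\ZZ$ shows that $\gamma$ is $\FF$-feasible. \hfill\IEEEQED

\appendices

\section{The Entropic Freiman--Ruzsa Theorem}\label{app:pfr}

For independent random variables $X,X'$ in a finite abelian group, let
\[
d[X;X']=H(X-X')-\tfrac12H(X)-\tfrac12H(X').
\]
Theorem 1.3 of \cite{ggmt} states the following. If the group is annihilated by an integer $q\ge2$, then there is a subgroup $\Lambda$ such that $d[X;U_\Lambda]$ and $d[X';U_\Lambda]$ are at most $Cq^3d[X;X']$. Here $U_\Lambda$ is uniform on $\Lambda$, and $C$ is an absolute constant. We use this consequence.

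\begin{lemma}\label{lem:pfr}
Let $u,x$ be independent in such a group. There is a subgroup $\Lambda$ such that, for every homomorphism $\pi$ and for $X\in\{u,x\}$,
\[
\big|H(\pi X)-\log|\pi\Lambda|\big|\le Cq^3\,[2H(u+x)-H(u)-H(x)].
\]
\end{lemma}
\begin{IEEEproof}
Apply the theorem to $u$ and $-x$. With $U_\Lambda$ independent of $X$, we have
\begin{align*}
2d[\pm X;U_\Lambda]&=I(X;X+U_\Lambda)+I(U_\Lambda;X+U_\Lambda),\\
H(\pi X)-\log|\pi\Lambda|&=I(\pi X;\pi(X+U_\Lambda))-I(\pi U_\Lambda;\pi(X+U_\Lambda)).
\end{align*}
By data processing, each term in the second line is at most the corresponding term in the first.
\end{IEEEproof}

\section{Proof of Lemma \ref{lem:var}}\label{app:var}

For nonnegative measures $\mu,\nu$ on a finite set,
\[
-2\log\sum\sqrt{\mu\nu}=\min_\tau[D(\tau\|\mu)+D(\tau\|\nu)],
\]
where $\tau$ ranges over probability laws and the minimizer is proportional to $\sqrt{\mu\nu}$. Take $\mu(s,z^n)=\Pi(s,z^n,\mathcal C)$ and $\nu(s,z^n)=Q(z^n)/|\mathcal S|$.

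The minimum of $D(\tau\|\nu)$ over $Q$ is $\log|\mathcal S|-H_\tau(S|Z^n)$. By the chain rule, $D(\tau\|\mu)$ is the minimum of $D(\tilde\Pi\|\Pi)$ over laws supported on $\mathcal C$ with $(S,Z^n)$-marginal $\tau$. This proves the formula.

The last minimum is attained by $\tilde\Pi=\Pi\cdot\mathbf 1_{\mathcal C}\cdot\tau/\mu$. Each of these three factors is a function of $(\Omega,Y^n)$ times a function of $(\Omega,Z^n)$. Hence $Y^n\markov\Omega\markov Z^n$ under $\tilde\Pi$. \hfill\IEEEQED

\section{Range Size and Zero Set in Theorem \ref{thm:exp}}\label{app:card}

Apply Carath\'eodory's theorem three times: to the law of $T$ given each value of $V$, then to that of $V$ given each value of $U$, and then to that of $U$ given each value of $X_2$. Each time, preserve the conditional laws of $Y$ and of $Z$. Also preserve the conditional averages of $c(T)$, $H(Z|T)$, $H(Y|V)$, $H(Z|V)$, $H(Y|U)$ and $H(Z|U)$. These are at most $|\mathcal Y|+|\mathcal Z|+4$ linear constraints, so $|\mathcal Y|+|\mathcal Z|+5$ values suffice at each stage. Neither $\Delta(P)$ nor $\mathcal R(P)$ changes.

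With bounded ranges, the constraints in \eqref{eq:E} are closed, $P$ ranges over a compact set, and $\Delta$ is lower semicontinuous. So the minimum is attained, and $E$ is lower semicontinuous. Finally, $E(R)=0$ means that $\Delta(P)=0$ and $(r_0,r_1,r_s)=(R_0,R_1,R_s)$ for some feasible pair. By Theorem \ref{thm:wo}, this is equivalent to $R\in\mathcal R$. \hfill\IEEEQED

\section{Proof of Corollary \ref{cor:sc}}\label{app:cor}

Choose $Q=P_{Z^n}$ and use $\sqrt{ab}\ge\min(a,b)$. This gives $\sqrt F\ge1-\delta-\varepsilon_Y-\varepsilon_Z$, so $E(R)\le\lambda$.

Let $(P,r)$ attain \eqref{eq:E}. Then $R$ satisfies \eqref{e1}--\eqref{e6} for $P$ up to $\lambda$, and $\Delta(P)\le\lambda$. Let $P^\circ$ have the same law of $T$ and the true channels.

The function $s\mapsto-s^2\log s^2$ is $(2/\ln2)$-Lipschitz on $[0,1]$, and $\sum(\sqrt p-\sqrt q)^2\le(\ln2)D(p\|q)$. By the Cauchy--Schwarz inequality, laws $p,q$ on $\kappa$ points therefore satisfy
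\[
|H(p)-H(q)|\le3\sqrt{\kappa D(p\|q)}.
\]
By convexity of divergence and concavity of the square root, the entropy of $Y$ or $Z$ given any function of $T$ changes by at most $3\sqrt{\lambda\max(|\mathcal Y|,|\mathcal Z|)}$ when $P$ is replaced by $P^\circ$. Each bound in \eqref{e1}--\eqref{e6} involves at most four such entropies. The last assertion of the corollary follows by compactness. \hfill\IEEEQED

\end{document}
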